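\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{assE}{Assumption E}
\newtheorem*{assC}{Assumption C}
\newtheorem*{assM}{Assumption M}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gf}{\Gamma_{\mathrm f}}
\newcommand{\Gw}{\Gamma_{\mathrm w}}
\newcommand{\nd}[1]{\|#1\|_{\mathrm{div}}}
\newcommand{\nH}[1]{\|#1\|_{H^1}}
\newcommand{\ninf}[1]{\|#1\|_{L^\infty}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
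\newcommand{\ds}{\,\mathrm{d}s}

\title[Lagrangian approximation of the Euler equations]
{Lagrangian finite element approximation of the Euler equations:
Convergence and uniformity in the Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Meshes that move with the fluid are a standard tool for simulating gases and liquids with moving boundaries. We prove that semi-discrete Lagrangian finite element methods of degree $k\geq4$ converge to smooth solutions of the Euler equations in two and three dimensions. The fluid may be bounded by flat walls and by free surfaces that satisfy the Taylor sign condition. Neither the flow nor the final time has to be small. For the method of Dobrev, Kolev, and Rieben, we show that no element inverts and that the velocity, density, pressure, and free surface converge with order $k$. For a mixed variant, we obtain the same order with constants independent of the Mach number $\eps\in[0,1]$, provided that the exact flows are uniformly smooth. The endpoint $\eps=0$ gives a convergent finite element method for fully nonlinear water waves with vorticity. The proofs combine a discrete Piola transform with an energy estimate for the time-differentiated mixed system.
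\end{abstract}

\maketitle

\section{Introduction}

In computations of implosions, impacts, or surface waves, it is convenient to let the mesh follow the fluid. Boundaries and interfaces are then tracked automatically, and no convective term has to be discretized. Such Lagrangian methods go back to von Neumann and Richtmyer~\cite{vNR}, and a widely used high-order finite element version is due to Dobrev, Kolev, and Rieben~\cite{DKR}. This article asks whether Lagrangian finite elements converge to smooth inviscid flows in several dimensions, and whether they can do so uniformly as the fluid becomes incompressible.

Let $X(t,x)$ be the position of the particle with label $x\in\Omega$, let $J=\det\nabla X$, and let $P$ be the pressure. The Euler equations take the form
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\rho X_{tt}+\dv(P\cof\nabla X)=\rho g\quad\text{in }\Omega\times(0,T),\\
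&P=0\ \text{ on }\Gf,\qquad (X-x)\cdot\nu=0\ \text{ on }\Gw .
\end{aligned}\right.
\end{equation}
Here $\rho=\rho(x)$ is the mass per unit reference volume, so that the density is $\rho/J$. The constant vector $g$ is gravity, $\Gf$ labels the free surface, and $\Gw$ is a rigid wall. The system is closed by the balance of the specific internal energy $\iota$ and an equation of state:
\begin{equation}\label{closureC}
\rho\iota_t+PJ_t=0,\qquad P=\fp(x,J,\iota).
\end{equation}
In a smooth flow each particle keeps its entropy, so $\iota$ can be eliminated. After scaling with the Mach number $\eps$, the closure becomes
\begin{equation}\label{closureM}
\eps^2P=\fq(x,J),\qquad \partial_J\fq<0 .
\end{equation}
For $\eps=0$ this relation fixes $J$, and \eqref{euler} describes an incompressible fluid. If in addition $\Gf\neq\emptyset$, it is the water wave problem, with arbitrary vorticity.

Although \eqref{euler} is a second-order quasilinear wave system, the finite element theory of nonlinear elastic waves~\cite{Mak} does not apply to it. A fluid does not resist shear, so the linearized energy controls the divergence of a displacement but not its gradient. The divergence is moreover taken in the moving coordinates, and its time derivative involves the full gradient. Finally, the energy loses control of the pressure as $\eps\to0$.

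Convergence to smooth Euler flows is known for several Lagrangian \emph{particle} methods. The closest results are those of Gallou\"et and M\'erigot~\cite{GM} and Gallou\"et, M\'erigot, and Natale~\cite{GMN}, who compute a regularized pressure by optimal transport; see also~\cite{FW} for smoothed particle hydrodynamics. For a mesh-based Lagrangian scheme, Despr\'es~\cite{Des} proved weak consistency. Boundary integral methods for irrotational water waves were analyzed in~\cite{BHL,HZ}. On fixed meshes, error estimates are available for the incompressible Euler equations~\cite{GSS,LS}, and the distance from a compressible numerical solution to the incompressible limit was estimated for viscous flow in~\cite{FLNNS}. We are not aware of a convergence proof for the method of~\cite{DKR} in more than one dimension, or for a finite element method for the nonlinear free-surface Euler equations. We provide both, and the latter uniformly in $\eps$.

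The idea behind the uniform estimate comes from the work of Meliani and Nikoli\'c~\cite{MN} on mixed elements for the Westervelt equation, which was developed further in~\cite{DN}. A finite element solution has no higher spatial derivatives to estimate. To obtain bounds that survive the vanishing of the damping, these authors therefore differentiate the discrete mixed system in time, start it from a mixed projection of the data, and exclude degeneracy by inverse estimates. In our setting the differentiated energy contains the acceleration, and the acceleration determines the pressure independently of $\eps$.

Two further ingredients deal with the lack of ellipticity. The first is the structure of the linearized free-surface problem exhibited by Lindblad~\cite{Lin03}, who works with vector fields pulled back to the labels. The second is a discrete version of this pull-back, whose defect is of lower order by superapproximation~\cite{NS}. As in~\cite{HM,DN}, the nonlinear estimates are closed by continuation in time.

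Section~\ref{sec:prelim} introduces the spaces and the discrete pull-back, and Section~\ref{sec:lin} treats the linearized problem. The main results are Theorem~\ref{thm:C} in Section~\ref{sec:C}, on the method of~\cite{DKR}, and Theorem~\ref{thm:M} in Section~\ref{sec:M}, on the uniform convergence of the mixed method.

\section{Theoretical preliminaries}\label{sec:prelim}

Let $d\in\{2,3\}$. The reference domain $\Omega$ is either a bounded Lipschitz polyhedral domain or the slab $\mathbb T^{d-1}\times(0,1)$. In the slab, $X-\id$ and all other fields are horizontally periodic. Each face of $\partial\Omega$ belongs either to $\Gw$ or to $\Gf$, and one of these sets may be empty. We denote the outer normal by $\nu$ and set
\[
V=\{v\in H^1(\Omega)^d:\ v\cdot\nu=0\text{ on }\Gw\}.
\]
The function $\rho$ is smooth and positive on $\overline\Omega$, and the integer $k\geq4$ is fixed. We do not require $X(0)=\id$, so the initial free surface may be curved.

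\begin{assE}
The pair $(X,P)$ solves \eqref{euler} on $[0,T]$. For some $C_0>0$, the norms of $X-\id$ and $P$ in $C^{k+6}([0,T]\times\overline\Omega)$ are at most $C_0$, and
\[
J\geq 1/C_0\ \text{ in }\Omega,\qquad -\partial_\nu P\geq 1/C_0\ \text{ on }\Gf .
\]
\end{assE}

This assumption is in force throughout. Its last inequality is the Taylor sign condition, without which the free-surface problem is in general ill-posed~\cite{Ebin}. For the existence theory of smooth solutions, see~\cite{Sch,Lin05a,Lin05b}.

\subsection{Discretization spaces}
Let $\mathcal T_h$ be a shape-regular, quasi-uniform family of conforming meshes of $\Omega$ by simplices or parallelepipeds. The space $V_h\subset V$ consists of the continuous fields that are piecewise in $\mathbb P_k$ or $\mathbb Q_k$, respectively. The scalar space $Q_h$ consists of piecewise polynomials of bounded degree and contains the constants. Both methods studied below seek $X_h(t)\in\id+V_h$ with
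\begin{equation}\label{mom}
(\rho X_{htt},v)-(P_h,\cof\nabla X_h:\nabla v)=(\rho g,v)\qquad\forall v\in V_h .
\end{equation}
They differ in how $P_h$ is obtained from $J_h=\det\nabla X_h$. All integrals are evaluated exactly.

\subsection{Properties of the interpolation and Piola operators}
Let $I_h$ be the nodal interpolant. As the walls are flat, it maps continuous fields in $V$ to $V_h$. We assume that a linear operator $\Pi_h$ with values in $Q_h$ is given, such that the second of the following bounds holds; the first is standard:
\begin{equation}\label{approx}
\|I_hv-v\|_{W^{1,\infty}}\lesssim h^k\|v\|_{C^{k+1}},\qquad
\ninf{\Pi_hq-q}\lesssim h^k\|q\|_{C^{k}} .
\end{equation}
We use the inverse estimates $\nH{v}\lesssim h^{-1}\|v\|$ on $V_h$ and $\ninf{q}\lesssim h^{-d/2}\|q\|$ for piecewise polynomials. We also need the superapproximation property~\cite{NS}: for a matrix field $M$,
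\begin{equation}\label{super}
\nH{I_h(Mv)-Mv}\lesssim h\,\|M\|_{C^{k+1}}\nH{v},\qquad v\in V_h .
\end{equation}
Indeed, on an element $\tau$ the error is bounded by $h^k$ times the derivatives of $Mv$ of order $k+1$. For $\mathbb Q_k$, only the pure derivatives along the edge directions enter. These derivatives annihilate $v$, and $\|v\|_{H^k(\tau)}\lesssim h^{1-k}\|v\|_{H^1(\tau)}$.

\begin{lemma}\label{lem:piola}
Let $Y$ be continuous and piecewise $C^2$, with $Y\in V$ or $Y\in\id+V$. Then $(\cof\nabla Y)\nu$ is parallel to $\nu$ on $\Gw$, and
\[
\int_\Omega\cof\nabla Y:\nabla v=0\qquad\text{for all }v\in V\text{ with }v=0\text{ on }\Gf .
\]
If $\Gf=\emptyset$, then $\int_\Omega J_h=\int_\Omega J$ for every $X_h\in\id+V_h$.
\end{lemma}

\begin{proof}
On each element, $\dv\cof\nabla Y=0$. On a face with normal $\nu$, the vector $(\cof\nabla Y)\nu$ is the cross product of the tangential derivatives of $Y$, or for $d=2$ the rotated tangential derivative. It therefore has no jump across interior faces. On a wall the tangential derivatives are tangent to the wall, so this vector is normal. Elementwise integration by parts gives the identity. For the last claim, take $Y=X+s(X_h-X)$ and $v=X_h-X$, and integrate over $s\in(0,1)$.
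\end{proof}

In particular, the exact solution satisfies \eqref{mom}. We put
\[
F=\nabla X,\qquad A=JF^{-1},\qquad\text{so that}\qquad \cof F:\nabla v=\dv(Av).
\]
The Piola transform $v\mapsto Av$ turns the moving divergence into a fixed one, but it does not preserve $V_h$. As a substitute, we define for $y\in V_h$
\begin{equation}\label{defU}
U(t)y=I_h\big(A(t)^{-1}y\big),\qquad K(t)y=A(t)U(t)y,\qquad S(t)y=K(t)y-y .
\end{equation}
These operators are tools of the analysis and do not enter \eqref{mom}.

\begin{lemma}\label{lem:U}
The operator $U(t)$ is a bijection of $V_h$, and $\|y\|\lesssim\|Uy\|$. For $0\leq l\leq3$ and $j\in\{0,1\}$,
\begin{equation}\label{US}
\|(\partial_t^lU)y\|_{H^j}\lesssim\|y\|_{H^j},\qquad
\nH{(\partial_t^lS)y}\lesssim h\nH{y}\lesssim\|y\| .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:piola}, $A^T\nu$ is a nonzero multiple of $\nu$ on $\Gw$. Hence $A$ and $A^{-1}$ preserve the wall condition, and $U$ maps $V_h$ into itself. Comparing nodal values shows that $U^{-1}v=I_h(Av)$. We have $(\partial_t^lU)y=I_h((\partial_t^lA^{-1})y)$ and $Sy=A\,(I_h-1)(A^{-1}y)$. All bounds now follow from \eqref{super}, the Leibniz rule, and the inverse estimate.
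\end{proof}

\subsection*{Notation}
The symbols $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\Omega)$. The constant hidden in $\lesssim$ may depend on $\Omega$, $T$, $k$, $\rho$, the equation of state, the mesh regularity, and the constants in our assumptions. It never depends on $h$ or $\eps$. The same applies to the threshold meant by ``small $h$''. The energy norm is
\[
\nd{z}^2=\|z\|^2+\|\dv z\|^2+\|z\cdot\nu\|_{L^2(\Gf)}^2\lesssim\nH{z}^2 .
\]
For a functional $\ell$ on $V_h$, we write $\|\ell\|_*$ and $\|\ell\|_0$ for the norms dual to $\nd{\cdot}$ and $\|\cdot\|$, respectively.

\section{\emph{A priori} analysis of the linearized momentum equation}\label{sec:lin}

We begin with the variation of the cofactor matrix in \eqref{mom}. At first sight it contributes an indefinite form of second order. Let $\delta_i=\sum_j(F^{-1})_{ji}\partial_j$ be the derivatives with respect to the current position. They commute, since $X$ is a local diffeomorphism. Define
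\[
b=\frac{\nabla P}{J},\qquad \sigma=-\frac{\partial_\nu P}{J},\qquad
H=JA^{-T}(\delta_i\delta_jP)_{ij}A^{-1},
\]
and the symmetric form
\begin{equation}\label{defc}
c(z,w)=(b\cdot z,\dv w)+(b\cdot w,\dv z)+(Hz,w)+\int_{\Gf}\sigma\,(z\cdot\nu)(w\cdot\nu).
\end{equation}
For a matrix $\Xi$, let $\cN(\Xi)=0$ if $d=2$ and $\cN(\Xi)=\cof\Xi$ if $d=3$.

\begin{lemma}\label{lem:second}
If $e\in V$ is continuous and piecewise $C^2$, and $v\in V_h$, then
\[
-\big(P,(\cof(F+\nabla e)-\cof F):\nabla v\big)=c(Ae,Av)+(\cN(\nabla e)\nabla P,v).
\]
\end{lemma}

\begin{proof}
The field $Pv\in V$ vanishes on $\Gf$. By Lemma~\ref{lem:piola} with $Y=X+e$ and with $Y=X$, the left-hand side equals $((\cof(F+\nabla e)-\cof F)\nabla P,v)$. The part of this expression that is nonlinear in $e$ is $(\cN(\nabla e)\nabla P,v)$. With the summation convention, the linear part is
\begin{align*}
&\int_\Omega J\big[(\delta_ie_i)(v_j\delta_jP)-v_i(\delta_ie_j)\delta_jP\big]\\
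&\qquad=\int_\Omega J\big[(\delta_ie_i)(v_j\delta_jP)-v_i\delta_i(e_j\delta_jP)+v_ie_j\delta_i\delta_jP\big].
\end{align*}
Put $z=Ae$ and $w=Av$. Then $J\delta_ie_i=\dv z$, $e_j\delta_jP=b\cdot z$, $v_j\delta_jP=b\cdot w$, and $Jv_i\delta_i=w\cdot\nabla$. The first and third terms are thus $(b\cdot w,\dv z)$ and $(Hz,w)$. The second is
\[
-\int_\Omega w\cdot\nabla(b\cdot z)=(b\cdot z,\dv w)-\int_{\partial\Omega}(b\cdot z)(w\cdot\nu).
\]
It remains to note that $w\cdot\nu=0$ on $\Gw$ and $b=-\sigma\nu$ on $\Gf$.
\end{proof}

Let $\kappa\gtrsim1$ be a coefficient that is bounded together with its first two time derivatives. It will be specified for each method. On $V_h$ we define the symmetric forms
\[
m(y,w)=(\rho Uy,Uw),\qquad a(y,w)=(\kappa\dv y,\dv w)+c(Ky,Kw).
\]
By Lemma~\ref{lem:U}, $m$ is coercive in $L^2$, and $m$ and $m_t$ are bounded in $L^2$. Since $K=1+S$ and $\sigma\gtrsim1$, the same lemma gives constants $\gamma,C>0$ with
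\[
c(Ky,Ky)\geq\gamma\|y\cdot\nu\|^2_{L^2(\Gf)}-C\|y\|(\|y\|+\|\dv y\|).
\]
Using Young's inequality, we conclude that, for $l\leq2$ and a larger $C$,
\begin{equation}\label{garding}
|(\partial_t^la)(y,w)|\lesssim\nd{y}\nd{w},\qquad \nd{y}^2\lesssim a(y,y)+C\|y\|^2 .
\end{equation}
This is the purpose of \eqref{defU}: in the variable $y$, differentiating the stiffness in time produces no uncontrolled gradient.

The next estimate will be used once for the error and once for its time derivative.

\begin{proposition}\label{prop:lin}
Let $\mathsf a(t)$ be symmetric forms satisfying \eqref{garding}. Let $Q\subset Q_h$ be a subspace, possibly $\{0\}$, and let $B(t):V_h\to L^2(\Omega)$ be linear. Let $\mu\geq0$, and let the coefficient $n$ satisfy $1\lesssim n\lesssim1$ and $|n_t|\lesssim1$. Suppose that $y\in C^2([0,t_*];V_h)$ and $\pi\in C^1([0,t_*];Q)$, with $t_*\leq T$, solve
\begin{equation}\label{linprob}
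\left\{\begin{aligned}
&m(y_{tt},w)+\mathsf a(y,w)-(\pi,Bw)=\ell_1(w)+\ell_2(w)&&\forall w\in V_h,\\
&(By_t+\mu n\pi_t+f,q)=0&&\forall q\in Q,
\end{aligned}\right.
\end{equation}
where $\ell_1$ is $C^1$ in time and $\ell_2$ and $f$ are continuous. Then $E=\|y_t\|^2+\nd{y}^2+\mu\|\pi\|^2$ satisfies
\[
E(t)\lesssim E(0)+\|\ell_1(0)\|_*^2+\int_0^t\big(E+\|\ell_{1t}\|_*^2+\|\ell_2\|_0^2\big)\ds+\Big|\int_0^t(\pi,f)\ds\Big| .
\]
\end{proposition}

\begin{proof}
With $w=y_t$ and $q=\pi$ the terms containing $B$ cancel, and we obtain
\begin{align*}
&\frac12\frac{\mathrm d}{\mathrm dt}\big[m(y_t,y_t)+\mathsf a(y,y)+\mu(n\pi,\pi)\big]\\
&\qquad=\frac12\big[m_t(y_t,y_t)+\mathsf a_t(y,y)+\mu(n_t\pi,\pi)\big]+\ell_1(y_t)+\ell_2(y_t)-(\pi,f).
\end{align*}
The bracket on the right is $O(E)$. We integrate in time and write
\[
\int_0^t\ell_1(y_t)\ds=[\ell_1(y)]_0^t-\int_0^t\ell_{1t}(y)\ds .
\]
The claim follows from \eqref{garding} and Young's inequality, because $\|y(t)\|^2\lesssim E(0)+\int_0^tE\ds$ and $\|\ell_1(t)\|_*^2\lesssim\|\ell_1(0)\|_*^2+\int_0^t\|\ell_{1t}\|_*^2\ds$.
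\end{proof}

We now bring the nonlinear error equation into the form \eqref{linprob}. For a smooth curve $X_h(t)\in\id+V_h$, we define $y(t)\in V_h$ by the splitting
\begin{equation}\label{split}
e=X_h-X=\eta+Uy,\qquad \eta=I_hX-X .
\end{equation}
We further set
\[
Bw=\cof\nabla X_h:\nabla Uw,\qquad Rw=Bw-\dv w,\qquad Y_l=h^k+\sum_{i\leq l}\|\partial_t^iy\| .
\]

\begin{lemma}\label{lem:error}
Let $h$ be small. The following statements hold at every time at which
\begin{equation}\label{small}
\|y\|+\|y_t\|\leq2h^{2+d/2}.
\end{equation}
\begin{enumerate}
\item[(i)] We have $\ninf{\nabla e}+\ninf{\nabla e_t}\lesssim h$ and $J_h\gtrsim1$. Moreover,
\[
\|Rw\|+\|R_tw\|\lesssim h\nH{w}\lesssim\|w\|,\qquad w\in V_h.
\]
\item[(ii)] For a fixed smooth function $\chi$, we have $\chi(x,J_h)-\chi(x,J)=\partial_J\chi(x,J)\dv y+r_\chi$, where $\|\partial_t^lr_\chi\|\lesssim Y_l$ for $l\leq2$.
\item[(iii)] We have $(J_h-J)_t=By_t+G_0$ and $(J_h-J)_{tt}=By_{tt}+G$. The term $G_0$ does not depend on $y_t$, and
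\[
\|G_0\|\lesssim Y_0,\qquad\|G\|\lesssim Y_1,\qquad\|G_t\|\lesssim Y_2 .
\]
\item[(iv)] Let $(X_h,P_h)$ solve \eqref{mom}, and let $P_h-P=\pi-\kappa\dv y+r$ for some functions $\pi$ and $r$. Then
\begin{equation}\label{erroreq}
m(y_{tt},w)+a(y,w)-(\pi,Bw)=\ell_1(w)+\ell_2(w)\qquad\forall w\in V_h,
\end{equation}
where
\begin{align*}
\|\partial_t^l\ell_1\|_*&\lesssim h^k+\|\partial_t^lr\|,&&l\leq2,\\
\|\partial_t^l\ell_2\|_0&\lesssim Y_{l+1}+\sum_{i\leq l}\big(\|\partial_t^ir\|+\|\dv\partial_t^iy\|\big),&&l\leq1 .
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{approx}, \eqref{US}, \eqref{small}, and the inverse estimates,
\begin{equation}\label{grad}
\ninf{\nabla e}+\ninf{\nabla e_t}\lesssim h,\qquad\|\partial_t^l\nabla e\|\lesssim h^{-1}Y_l\quad(l\leq2).
\end{equation}
Statement (i) follows, since $Rw=\dv Sw+(\cof\nabla X_h-\cof F):\nabla Uw$.

Let $\Phi(t,x,\nabla e)$ be a Taylor remainder that vanishes to second order at $\nabla e=0$. For $l\leq2$, its $l$th total time derivative is bounded pointwise by $C(|\nabla e|+|\nabla e_t|)\sum_{i\leq l}|\partial_t^i\nabla e|$. Hence \eqref{grad} gives
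\begin{equation}\label{quad}
\|\partial_t^l[\Phi(t,x,\nabla e)]\|\lesssim Y_l,\qquad l\leq2 .
\end{equation}
Now $\cof F:\nabla e=\dv y+\dv(Sy+A\eta)$. Thus $r_\chi$ is the sum of $\partial_J\chi\,\dv(Sy+A\eta)$ and such a remainder, and (ii) follows from \eqref{US}.

For (iii), write $J_h-J=\dv(Ky+A\eta)+N(t,x,\nabla e)$, where
\[
N(t,x,\Xi)=\det(F+\Xi)-\det F-\cof F:\Xi .
\]
Note that $N_\Xi(t,x,\nabla e)=\cof\nabla X_h-\cof F$. Differentiation gives
\begin{align*}
G_0={}&\dv\big(S_ty+(A\eta)_t\big)+N_\Xi:\nabla(\eta_t+U_ty)+N_t,\\
G={}&\dv\big(2S_ty_t+S_{tt}y+(A\eta)_{tt}\big)+N_\Xi:\nabla(\eta_{tt}+2U_ty_t+U_{tt}y)\\
&+N_{tt}+2N_{t\Xi}:\nabla e_t+N_{\Xi\Xi}[\nabla e_t,\nabla e_t],
\end{align*}
where subscripts on $N$ are partial derivatives. The divergence terms and their time derivatives are bounded by \eqref{approx} and \eqref{US}. The factor $N_\Xi$ and its total time derivative are $O(h)$ in $L^\infty$, which compensates the inverse estimate on the adjacent gradient. The remaining terms vanish to second order in $(\nabla e,\nabla e_t)$ and are bounded as in \eqref{quad}.

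For (iv), we subtract the exact momentum equation from \eqref{mom} with $v=Uw$. By Lemma~\ref{lem:second},
\[
(\rho e_{tt},Uw)+c(Ky+A\eta,Kw)+(\cN(\nabla e)\nabla P,Uw)-(P_h-P,Bw)=0 .
\]
This is \eqref{erroreq} with
\begin{align*}
\ell_1(w)&=(r,\dv w)-c(A\eta,Kw),\\
\ell_2(w)&=(r-\kappa\dv y,Rw)-\big(\rho(\eta_{tt}+2U_ty_t+U_{tt}y)+\cN(\nabla e)\nabla P,\,Uw\big).
\end{align*}
The stated bounds follow from (i), \eqref{approx}, \eqref{US}, and \eqref{quad}.
\end{proof}

\section{\emph{A priori} error analysis of the compressible Euler equations}\label{sec:C}

We first consider the closure \eqref{closureC}. Let $Q_h$ be the space of discontinuous piecewise $\mathbb P_{k-1}$ or $\mathbb Q_{k-1}$ functions. Let $\Pi_h$ be the orthogonal projection onto $Q_h$ for the inner product $(\rho\,\cdot,\cdot)$. Written in the reference domain and without artificial viscosity, the semi-discrete method of~\cite{DKR} consists of \eqref{mom} and
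\begin{equation}\label{dkr}
(\rho\iota_{ht}+P_hJ_{ht},q)=0\quad\forall q\in Q_h,\qquad P_h=\fp(x,J_h,\iota_h),
\end{equation}
where $\iota_h(t)\in Q_h$. We start it from
\begin{equation}\label{dkrinit}
X_h(0)=I_hX(0),\qquad X_{ht}(0)=I_hX_t(0),\qquad\iota_h(0)=\Pi_h\iota(0).
\end{equation}

\begin{assC}
The relations \eqref{closureC} hold with $\|\iota\|_{C^{k+6}}\leq C_0$. The function $\fp$ is smooth in a neighborhood of the range of $(x,J,\iota)$. Along the solution, $\kappa:=-\partial_J\fp\geq1/C_0$, and $\beta:=\partial_\iota\fp$ satisfies $P\beta\geq0$.
\end{assC}

The sign conditions hold for an ideal gas, and for a liquid with the stiffened gas law at nonnegative pressure.

\begin{theorem}\label{thm:C}
Let $k\geq4$ and let Assumptions E and C hold. There are $\overline h>0$ and $C>0$ such that, for $h\leq\overline h$, problem \eqref{mom}, \eqref{dkr}, \eqref{dkrinit} has a unique solution on $[0,T]$. At all times, $J_h\geq1/C$ and
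\begin{multline*}
\|X_h-X\|+\|X_{ht}-X_t\|+\|J_h-J\|+\|\iota_h-\iota\|+\|P_h-P\|\\
+\|(X_h-X)\cdot(\cof F)\nu\|_{L^2(\Gf)}\leq Ch^k .
\end{multline*}
\end{theorem}

Since $(\cof F)\nu$ is normal to the exact free surface, the last term measures the error in the position of that surface.

\begin{proof}
The method is a smooth system of ordinary differential equations, so it has a unique maximal solution. With $y$ from \eqref{split} and $\varphi=P/\rho$, define
\[
\omega=\iota_h-\Pi_h\iota+\Pi_h(\varphi\dv y),\qquad
\cE=\nd{y}^2+\|y_t\|^2+\|\omega\|^2,\qquad Z=h^k+\cE^{1/2}.
\]
The function $\omega$ plays the role of the entropy error. By \eqref{dkrinit}, $\cE(0)=0$. We work on an interval $[0,t_*]\subset[0,T]$ on which $\cE^{1/2}\leq h^{2+d/2}$, so that Lemma~\ref{lem:error} applies.

\emph{Step 1: The thermodynamic variables.} By Lemma~\ref{lem:error}(ii), $J_h-J=\dv y+r_J$ with $\|r_J\|+\|r_{Jt}\|\lesssim Z$. The definition of $\omega$ then gives
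\[
\ninf{J_h-J}+\ninf{\iota_h-\iota}\lesssim h,\qquad\|J_h-J\|+\|\iota_h-\iota\|+\|P_h-P\|\lesssim Z .
\]
The two energy equations read $\iota_{ht}=-\Pi_h(P_hJ_{ht}/\rho)$ and $\Pi_h\iota_t=-\Pi_h(PJ_t/\rho)$. The terms with $\dv y_t$ therefore cancel in $\omega_t$, and
\begin{equation}\label{omega}
\omega_t=\Pi_h\big(\varphi_t\dv y-\varphi\,r_{Jt}-(P_h-P)J_{ht}/\rho\big),\qquad\|\omega_t\|\lesssim Z .
\end{equation}
It follows that $\|(J_h-J)_t\|+\|(\iota_h-\iota)_t\|\lesssim h^{-1}Z$. Next, expand
\[
P_h-P=-\kappa(J_h-J)+\beta(\iota_h-\iota)+N_P .
\]
The remainder $N_P$ is quadratic in $(J_h-J,\iota_h-\iota)$, so the preceding bounds yield $\|N_P\|+\|\partial_tN_P\|\lesssim Z$. Hence $P_h-P=\pi-\kappa\dv y+r$, where
\[
\pi=-\beta\,\Pi_h(\varphi\dv y),\qquad r=-\kappa r_J+\beta(\omega+\Pi_h\iota-\iota)+N_P,\qquad\|r\|+\|r_t\|\lesssim Z .
\]

\emph{Step 2: Symmetrization.} The projection $\Pi_h$ acts element by element and so commutes with piecewise constant factors. Therefore $\|\Pi_h(\psi q)-\psi\Pi_hq\|\lesssim h\ninf{\nabla\psi}\|q\|$ for Lipschitz $\psi$ and $q\in L^2(\Omega)$. Together with $h\|\dv w\|+\|Rw\|\lesssim\|w\|$, this gives
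\begin{align*}
-(\pi,Bw)&=\big(\rho\,\Pi_h(\varphi\dv y),\Pi_h(\beta\rho^{-1}\dv w)\big)-(\pi,Rw)\\
&=\big(\beta\varphi\,\Pi_h\dv y,\Pi_h\dv w\big)-\ell_3(w),
\qquad\|\ell_3\|_0\lesssim\|\dv y\| .
\end{align*}
Since $\beta\varphi\geq0$, the symmetric form $\mathsf a(y,w)=a(y,w)+(\beta\varphi\,\Pi_h\dv y,\Pi_h\dv w)$ satisfies \eqref{garding}. Equation \eqref{erroreq} becomes
\[
m(y_{tt},w)+\mathsf a(y,w)=\ell_1(w)+(\ell_2+\ell_3)(w),
\]
with $\|\ell_1\|_*+\|\ell_{1t}\|_*+\|\ell_2+\ell_3\|_0\lesssim Z$.

\emph{Step 3: Continuation.} Proposition~\ref{prop:lin} with $Q=\{0\}$, combined with \eqref{omega}, yields $\cE(t)\lesssim h^{2k}+\int_0^t\cE\ds$. By Gronwall's inequality, $\cE^{1/2}\leq Ch^k$ on $[0,t_*]$, with $C$ independent of $t_*$. As $k>2+d/2$, this is at most $\frac12h^{2+d/2}$ for small $h$. By continuity, the assumed bound on $\cE$ holds for as long as the solution exists in $[0,T]$. For fixed $h$, that bound confines the solution to a compact subset of the domain of the differential equation. The solution therefore exists on $[0,T]$. The error estimate follows from Step~1 and $Ae=A\eta+Ky$.
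\end{proof}

\section{Uniform discretization of the Euler equations in mixed form}\label{sec:M}

The constant in Theorem~\ref{thm:C} depends on the stiffness of the fluid, and the method has no meaning for $\eps=0$. We now turn to the closure \eqref{closureM} with $\eps\in[0,1]$. Here $\fq$ is a fixed smooth function on $\overline\Omega\times(0,\infty)$ with $\partial_J\fq<0$. We denote the inverse of $\fq(x,\cdot)$ by $\cV(x,\cdot)$ and suppress the argument $x$. In terms of
\[
\lambda=P-\tfrac12\fq(J),\qquad\mu=\frac{2\eps^2}{2-\eps^2}\in[0,2],
\]
relation \eqref{closureM} is equivalent to $J=\cV(\mu\lambda)$. The mixed method seeks $X_h(t)\in\id+V_h$ and $\lambda_h(t)\in Q_h$ that satisfy \eqref{mom} and
\begin{equation}\label{mixed}
(J_h-\cV(\mu\lambda_h),q)=0\quad\forall q\in Q_h,\qquad P_h=\lambda_h+\tfrac12\fq(J_h).
\end{equation}
Thus a stiffness of order one is evaluated pointwise, and the rest is treated in mixed form. Similar splittings are used in nearly incompressible elasticity~\cite{BS} and, as subzonal pressures, in Lagrangian codes~\cite{CS}. For us the pointwise part supplies the coefficient
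\[
\kappa=-\tfrac12\partial_J\fq(J)\gtrsim1,
\]
which absorbs the first two terms of \eqref{defc} even when $\eps=0$.

Let $Q_h^0=Q_h$ if $\Gf\neq\emptyset$. Otherwise, let $Q_h^0$ be the subspace of functions with zero mean.

\begin{assM}
Relation \eqref{closureM} holds, and there is $\beta_0>0$, independent of $h$, such that
\[
\sup_{0\neq w\in V_h}\frac{(q,\dv w)}{\nH{w}}\geq\beta_0\|q\|\qquad\forall q\in Q_h^0 .
\]
\end{assM}

This is the inf-sup condition of the Stokes problem. Pairs that satisfy it together with \eqref{approx} include $\mathbb Q_k$--$\mathbb P_{k-1}^{\rm disc}$ and, under the usual mild conditions on the mesh, the Taylor--Hood pair $\mathbb P_k$--$\mathbb P_{k-1}$; see~\cite[Ch.~8]{BBF}.

We will use the positive weights
\[
n=-\cV'(\mu\lambda),\qquad n_h=-\cV'(\mu\lambda_h),\qquad
\overline n=-\int_0^1\cV'\big(\mu\lambda+s\mu(\lambda_h-\lambda)\big)\ds .
\]
If $\Gf=\emptyset$ and $\eps=0$, the pressure is determined only up to a function of time. In that case we normalize it by $(n\lambda,1)=(n\lambda_h,1)=0$. For every $\eps\in[0,1]$ we then have
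\begin{equation}\label{mean}
(\overline n(\lambda_h-\lambda),1)=0\qquad\text{if }\Gf=\emptyset .
\end{equation}
For $\eps>0$, this follows from Lemma~\ref{lem:piola} and \eqref{mixed} with $q=1$.

\begin{lemma}\label{lem:infsup}
Let $\tilde B:V_h\to L^2(\Omega)$ be linear with $\|\tilde Bw-\dv w\|\lesssim h\nH{w}$, and let $1\lesssim\tilde n\lesssim1$. Under Assumption M and for small $h$,
\[
\|q\|\lesssim\sup_{0\neq w\in V_h}\frac{(q,\tilde Bw)}{\nH{w}}+|(\tilde nq,1)|\qquad\forall q\in Q_h .
\]
The last term can be omitted if $\Gf\neq\emptyset$.
\end{lemma}

\begin{proof}
Write $q=q^0+q^1$, where $q^0\in Q_h^0$ and $q^1$ is a constant, equal to zero if $\Gf\neq\emptyset$. Then $(q,\dv w)=(q^0,\dv w)$. So $\beta_0\|q^0\|$ is at most the supremum plus $Ch\|q\|$. Moreover, $|q^1|\lesssim|(\tilde nq,1)|+\|q^0\|$. The term $Ch\|q\|$ is absorbed for small $h$.
\end{proof}

We split the multiplier error as $\lambda_h-\lambda=\pi+\zeta$ with $\zeta=\Pi_h\lambda-\lambda$. If Proposition~\ref{prop:lin} were applied to $(y,\pi)$, it would leave the term $\int_0^t(\pi,G_0)\ds$, while the energy controls only $\mu\|\pi\|^2$. Gronwall's inequality would then give a constant that grows exponentially in $1/\eps$. Following the idea of~\cite[Section~5]{MN}, we apply the proposition to $(y_t,\pi_t)$ instead and use the energy
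\[
\cE=\nd{y}^2+\nd{y_t}^2+\|y_{tt}\|^2+\|\pi\|^2+\mu\|\pi_t\|^2 .
\]

\begin{proposition}\label{prop:unif}
Let Assumptions E and M hold and let $h$ be small. Let $(X_h,\lambda_h)$ be a smooth solution of \eqref{mom}, \eqref{mixed} on $[0,t_*]\subset[0,T]$ with $\cE^{1/2}\leq h^{2+d/2}$. Then
\[
\cE(t)\lesssim\cE(0)+h^{2k},\qquad t\in[0,t_*],
\]
with a constant independent of $h$, $\eps$, and $t_*$.
\end{proposition}

\begin{proof}
Put $Z=h^k+\cE^{1/2}$. Lemma~\ref{lem:error} applies, and the inverse estimate gives
\[
\ninf{\lambda_h-\lambda}+\sqrt\mu\,\ninf{(\lambda_h-\lambda)_t}\lesssim h^2 .
\]
Hence $n_h$ and $\overline n$ lie between two positive constants, and $n_{ht}=-\mu\cV''(\mu\lambda_h)\lambda_{ht}$ is bounded. By Lemma~\ref{lem:error}(ii),
\[
P_h-P=\pi-\kappa\dv y+r,\qquad r=\zeta+\tfrac12r_\fq,\qquad\|\partial_t^lr\|\lesssim Y_l\quad(l\leq2),
\]
so \eqref{erroreq} holds.

\emph{Step 1: The pressure.} Equation \eqref{erroreq} shows that $|(\pi,Bw)|\lesssim(Y_2+\nd{y})\nH{w}$. If $\Gf=\emptyset$, then $|(\overline n\pi,1)|\lesssim h^k$ by \eqref{mean}. Lemma~\ref{lem:infsup} therefore yields
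\begin{equation}\label{pressure}
\|\pi\|\lesssim h^k+\nd{y}+\|y_t\|+\|y_{tt}\| .
\end{equation}

\emph{Step 2: The differentiated system.} We differentiate \eqref{erroreq} once. Since $B_t=R_t$,
\begin{equation}\label{diff1}
m(y_{ttt},w)+a(y_t,w)-(\pi_t,Bw)=\tilde\ell_1(w)+\tilde\ell_2(w),
\end{equation}
where
\[
\tilde\ell_1=\ell_{1t}-a_t(y,\cdot),\qquad\tilde\ell_2=\ell_{2t}-m_t(y_{tt},\cdot)+(\pi,R_t\,\cdot).
\]
By Lemma~\ref{lem:error} and \eqref{garding}, $\|\tilde\ell_1\|_*+\|\tilde\ell_{1t}\|_*+\|\tilde\ell_2\|_0\lesssim Z$.

Next we subtract $J=\cV(\mu\lambda)$ from the constraint in \eqref{mixed} and differentiate twice. By Lemma~\ref{lem:error}(iii),
\begin{equation}\label{diff2}
(By_{tt}+\mu n_h\pi_{tt}+G+\mu\tilde G,q)=0\qquad\forall q\in Q_h,
\end{equation}
where $\tilde G=n_{ht}\pi_t+\partial_t\big(n_h\zeta_t+(n_h-n)\lambda_t\big)$. We have $\|\tilde G\|\lesssim h^k+\|\pi\|+\|\pi_t\|$, and thus $\mu|(\pi_t,\tilde G)|\lesssim Z^2$.

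\emph{Step 3: The energy estimate.} Equations \eqref{diff1} and \eqref{diff2} form a system of type \eqref{linprob} for $(y_t,\pi_t)$. Write
\[
\mathcal R(t)=h^{2k}+\cE(0)+\int_0^t\cE\ds .
\]
Integration in time gives $\nd{y(t)}^2+Y_1(t)^2\lesssim\mathcal R(t)$. Together with Proposition~\ref{prop:lin} and \eqref{pressure}, this implies
\[
\cE(t)\lesssim\mathcal R(t)+\Big|\int_0^t(\pi_t,G)\ds\Big| .
\]
There is no uniform bound for $\pi_t$. However, $G$ does not contain $y_{tt}$, so we can move the time derivative onto it. By Lemma~\ref{lem:error}(iii),
\[
\Big|\int_0^t(\pi_t,G)\ds\Big|=\Big|\big[(\pi,G)\big]_0^t-\int_0^t(\pi,G_t)\ds\Big|
\lesssim\cE(t)^{1/2}\,Y_1(t)+\mathcal R(t).
\]
Young's inequality now gives $\cE(t)\lesssim\mathcal R(t)$, and Gronwall's inequality completes the proof.
\end{proof}

The energy $\cE(0)$ contains the initial acceleration, so the discrete initial data must be chosen with care. In the construction that follows, all exact quantities are evaluated at $t=0$. For a sufficiently large constant $\Lambda$, we define $(X_h^0,\lambda_h^0)\in(\id+V_h)\times Q_h$ by the nonlinear mixed projection
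\begin{equation}\label{proj}
\left\{\begin{aligned}
&\Lambda(X_h^0-X,v)-(P_h^0,\cof\nabla X_h^0:\nabla v)=-(P,\cof F:\nabla v)&&\forall v\in V_h,\\
&(J_h^0-\cV(\mu\lambda_h^0),q)=0&&\forall q\in Q_h,
\end{aligned}\right.
\end{equation}
supplemented by \eqref{mean}. Here $J_h^0=\det\nabla X_h^0$ and $P_h^0=\lambda_h^0+\frac12\fq(J_h^0)$.

Write $X_h^0=I_hX+Uy^0$, and evaluate $n_h$ at $\lambda_h^0$. Let $\lambda_h^1=\Pi_h\lambda_t+\pi^1$. We take $\pi^1=0$ if $\Gf\neq\emptyset$; otherwise $\pi^1$ is the constant for which $(n_h\lambda_h^1-n\lambda_t,1)=0$. The initial velocity is
\begin{equation}\label{vel}
X_h^1=I_hX_t+U_ty^0+Uy^1,
\end{equation}
where $y^1\in V_h$ has the least $H^1$ norm subject to
\begin{equation}\label{velconstr}
(\cof\nabla X_h^0:\nabla X_h^1+\mu n_h\lambda_h^1,q)=0\qquad\forall q\in Q_h .
\end{equation}
Since $\mu\lambda_t=-J_t/n$, the pair $(X_h^0,X_h^1)$ is determined by $X(0)$, $X_t(0)$, and $P(0)$.

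\begin{lemma}\label{lem:init}
Let Assumptions E and M hold. There are constants $\Lambda$ and $L$, independent of $h$ and $\eps$, such that the following holds for small $h$. Problem \eqref{proj} has exactly one solution with
\begin{equation}\label{ball}
\nd{A(X_h^0-I_hX)}+\|\lambda_h^0-\Pi_h\lambda\|\leq Lh^k,
\end{equation}
and $X_h^1$ is well defined. Problem \eqref{mom}, \eqref{mixed} with $(X_h,X_{ht})(0)=(X_h^0,X_h^1)$ has a unique local solution. This solution is smooth in time, and $\cE(0)\lesssim h^{2k}$.
\end{lemma}

\begin{proof}
\emph{Step 1: The position.} Put $\xi=X_h^0-I_hX$, $e=\eta+\xi$, $\pi=\lambda_h^0-\Pi_h\lambda$, and $Dv=\dv(Av)$. Fix $\Lambda$ so large that
\[
\hat a(u,v)=\Lambda(u,v)+(\kappa Du,Dv)+c(Au,Av)
\]
is coercive on $V$ for the norm $\nd{Av}$. We expand
\begin{gather*}
P_h^0-P=\pi+\zeta-\kappa De+N_P,\qquad J_h^0-J=De+N_J,\\
\overline n(\pi+\zeta)=n(\pi+\zeta)+N_\cV .
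\end{gather*}
The remainders $N_P$ and $N_J$ are quadratic in $\nabla e$, and $N_\cV$ is quadratic in $\pi+\zeta$. By Lemmas~\ref{lem:piola} and~\ref{lem:second}, the projection problem is equivalent to
\begin{equation}\label{projlin}
\begin{aligned}
\hat a(\xi,v)-(\pi,Dv)&=f_0(v)&&\forall v\in V_h,\\
(D\xi+\mu n\pi,q)&=(f_1,q)&&\forall q\in Q_h^0,\\
(n\pi,1)&=f_2&&\text{(only if $\Gf=\emptyset$)},
\end{aligned}
\end{equation}
where
\begin{align*}
f_0(v)={}&-\hat a(\eta,v)+(\zeta+N_P,Dv)-(\cN(\nabla e)\nabla P,v)\\
&+\big(P_h^0-P,(\cof\nabla X_h^0-\cof F):\nabla v\big),\\
f_1={}&-D\eta-N_J-\mu(n\zeta+N_\cV),\qquad f_2=-(n\zeta+N_\cV,1).
\end{align*}

First regard the right-hand sides as given. Let $|f|$ be the sum of $\|f_1\|$, $|f_2|$, and the norm of $f_0$ dual to $\nd{Av}$. Lemma~\ref{lem:infsup} with $\tilde B=DU$ gives $\|\pi\|\lesssim\nd{A\xi}+|f|$. Test \eqref{projlin} with $v=\xi$ and with the component of $\pi$ in $Q_h^0$. Since $(D\xi,1)=0$ if $\Gf=\emptyset$, we obtain
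\[
\hat a(\xi,\xi)+\mu(n\pi,\pi)\lesssim|f|\,(\nd{A\xi}+\|\pi\|).
\]
Thus $\nd{A\xi}+\|\pi\|\lesssim|f|$, uniformly in $\mu\in[0,2]$. In particular, the square linear system \eqref{projlin} is uniquely solvable.

Now let $f$ depend on $(\xi,\pi)$ in the ball \eqref{ball}, with $L\geq1$, and suppose that $\theta:=Lh^{k-2-d/2}\leq1$. The inverse estimates give
\[
\ninf{\nabla e}\lesssim\theta h,\qquad\ninf{P_h^0-P}+\ninf{\pi+\zeta}\lesssim\theta h^2 .
\]
Denote by $[\,\cdot\,]$ the difference of a quantity between two points of the ball. Then
\begin{gather*}
\|[N_P]\|+\|[N_J]\|+\|[\cN(\nabla e)]\|\lesssim\theta h\|\nabla[\xi]\|\lesssim\theta\|[\xi]\|,\\
\|[N_\cV]\|\lesssim\theta\|[\pi]\|,\qquad\|[P_h^0]\|\lesssim\nd{A[\xi]}+\|[\pi]\| .
\end{gather*}
The last term of $f_0$ changes by at most
\[
C\big(\theta h\|[P_h^0]\|+\theta h^2\|\nabla[\xi]\|\big)\|\nabla v\|\lesssim\theta\big(\nd{A[\xi]}+\|[\pi]\|\big)\|v\| .
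\]
So $f$ has Lipschitz constant $O(\theta)$ on the ball, and $|f|\lesssim h^k$ at its center. Choosing $L$ large and then $h$ small, we obtain a unique solution in the ball from the contraction principle. By Lemma~\ref{lem:U}, $\nd{y^0}\lesssim h^k$.

\emph{Step 2: The velocity.} Since $J_t+\mu n\lambda_t=0$, condition \eqref{velconstr} reads
\[
(By^1+f_3,q)=0\quad\forall q\in Q_h,\qquad f_3=G_0+\mu(n_h\lambda_h^1-n\lambda_t).
\]
Lemma~\ref{lem:error}, applied with $y=y^0$ and $y_t=0$, gives $\|G_0\|\lesssim h^k$. Also $\|n_h-n\|+|\pi^1|\lesssim h^k$, so $\|f_3\|\lesssim h^k$. If $\Gf=\emptyset$, then $f_3$ and $By^1$ have zero mean, by Lemma~\ref{lem:piola} and the choice of $\pi^1$. It thus suffices to test with $q\in Q_h^0$. On this space, Lemma~\ref{lem:infsup} with $\tilde n=1$ is an inf-sup condition for $B$. Hence $y^1$ exists and $\nH{y^1}\lesssim h^k$.

\emph{Step 3: Local existence.} Let $\mu>0$. By the strict monotonicity of $\cV$ and the implicit function theorem, the constraint determines $\lambda_h$ uniquely and locally as a smooth function of $X_h$. So \eqref{mom} is a smooth ordinary differential equation. By \eqref{proj} and \eqref{velconstr}, its solution satisfies $\lambda_h(0)=\lambda_h^0$ and $\lambda_{ht}(0)=\lambda_h^1$.

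Let $\mu=0$. Equation \eqref{mom}, the twice differentiated constraint on $Q_h^0$, and the normalization (if $\Gf=\emptyset$) form a square linear system for $(X_{htt},\lambda_h)$. In the homogeneous system, testing with the acceleration shows that it vanishes. Lemma~\ref{lem:infsup} then shows that the multiplier vanishes whenever \eqref{small} holds. We again obtain a smooth ordinary differential equation. Its solution satisfies the constraint, because the constraint and its first derivative hold at $t=0$.

\emph{Step 4: The acceleration.} We have $y(0)=y^0$ and $y_t(0)=y^1$, so $Y_1\lesssim h^k$ at $t=0$. Put $\vartheta=\lambda_h(0)-\lambda_h^0$. Combining \eqref{proj} with the discrete and exact momentum equations at $t=0$ gives
\[
(\rho e_{tt},Uw)-(\vartheta,Bw)=\Lambda(e,Uw).
\]
It follows that
\[
|m(y_{tt},w)-(\vartheta,Bw)|\lesssim h^k\|w\|\qquad\forall w\in V_h .
\]
If $\mu>0$, then $\vartheta=0$ and $\pi_t(0)=\pi^1$, and the choice $w=y_{tt}$ completes the proof. If $\mu=0$, Lemma~\ref{lem:infsup} and the normalization give $\|\vartheta\|\lesssim\|y_{tt}\|+h^k$. The twice differentiated constraint gives $(\vartheta,By_{tt})=-(\vartheta,G)$, where $\|G\|\lesssim h^k$. Taking $w=y_{tt}$, we conclude that $\|y_{tt}\|+\|\vartheta\|\lesssim h^k$.
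\end{proof}

\begin{theorem}\label{thm:M}
Let $k\geq4$ and $\eps\in[0,1]$, and let Assumptions E and M hold. There are $\overline h>0$ and $C>0$, which are independent of $\eps$ and depend on the exact solution only through $C_0$, with the following property. For $h\leq\overline h$, problem \eqref{mom}, \eqref{mixed} with the initial data \eqref{proj}--\eqref{ball} has a unique solution on $[0,T]$. At all times, $J_h\geq1/C$ and
\begin{multline*}
\sum_{l=0}^2\|\partial_t^l(X_h-X)\|+\|J_h-J\|+\|P_h-P\|\\
+\|(X_h-X)\cdot(\cof F)\nu\|_{L^2(\Gf)}\leq Ch^k .
\end{multline*}
Moreover, $\ninf{\nabla(X_h-X)}+\ninf{\nabla(X_h-X)_t}\leq Ch^{k-1-d/2}$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:init} provides a local solution with $\cE(0)^{1/2}\lesssim h^k$. On any interval $[0,t_*]$ on which $\cE^{1/2}\leq h^{2+d/2}$, Proposition~\ref{prop:unif} gives
\[
\cE^{1/2}\leq Ch^k\leq\tfrac12h^{2+d/2}
\]
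for small $h$, because $k>2+d/2$. By continuity, this bound holds for as long as the solution exists in $[0,T]$. For fixed $h$ and $\eps$, it keeps $(X_h,X_{ht},\lambda_h)$ in a compact set on which Step~3 in the proof of Lemma~\ref{lem:init} applies. Hence the solution extends uniquely to $[0,T]$. The error bounds follow from $\cE^{1/2}\lesssim h^k$, the splitting \eqref{split}, Lemma~\ref{lem:error}(ii), and the inverse estimates.
\end{proof}

The pressure estimate carries no factor of $\eps$. For $\eps=0$ in the slab, with a wall at the bottom and a free surface on top, the theorem covers periodic gravity water waves of finite amplitude, with vorticity and variable density.

\begin{remark}[On the uniformity in the Mach number]
For a family of flows indexed by $\eps$, the estimate is uniform whenever Assumption~E holds with a common $C_0$. This means that the flows are well prepared in the sense of the bounded derivative principle~\cite{BK}. Acoustic waves of frequency $1/\eps$ and amplitude of order one are excluded. The incompressible limit of the exact solutions is studied in~\cite{Sch,LL}.
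\end{remark}

\begin{remark}[On the order and the polynomial degree]
The order $k$ is the approximation order of the spaces $Q_h$ of degree $k-1$. It is therefore optimal for $\iota_h$ and $\lambda_h$. For the velocity it is one below the order of best approximation in $L^2$. The restriction $k\geq4$ is used only to ensure $h^k=o(h^{2+d/2})$. Our argument does not decide whether the methods converge for $k\leq3$.
\end{remark}

\section{Conclusion}

Lagrangian finite elements of degree $k\geq4$ converge with order $k$ on every time interval on which the Euler flow is smooth and any free surface obeys the Taylor sign condition. This holds for the method of Dobrev, Kolev, and Rieben. For the mixed method it holds uniformly down to the incompressible equations. The discrete Piola transform removes the derivative loss caused by the moving divergence, and the time-differentiated mixed system controls the pressure at every Mach number. Lower degrees, curved walls, quadrature, time stepping, and flows with shocks are not covered by these results.

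\end{document}
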